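\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[body={14cm,22cm}]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{exa}[equation]{Example}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\X{{\bf X}}

\begin{document}

\title[Integral Points in Subvarieties of Homogeneous Spaces]
{Counting Integral Points in Subvarieties of Certain Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

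\section*{\it Abstract}

We prove Birch's theorem with affine space replaced by the variety of $n\times n$ matrices, or symmetric matrices, of given non-zero determinant. For any system of equations whose rank is large in terms of the degrees, and for large $n$, the number of integral solutions is given with a power saving by the product of the local densities, twisted by and summed over the Brauer group. The required rank does not depend on $n$. The main ingredient is a Weyl inequality over $SL_n(\Z)$ which saves an arbitrarily large power. As applications we count prime values of polynomials on $SL_n(\Z)$, bound sharply the number of its elements on subvarieties, and count matrices with given determinant and trace.

\bigskip

{\it MSC classification} : 11P55, 11D45, 11C20, 11N32, 14F22, 20G30

\medskip

{\it Keywords} : integral point, homogeneous space, circle method, Brauer group.

\section{Introduction}

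There are two general methods for counting integral points on affine varieties. The circle method, in the form given by Birch \cite{Bi} and extended in \cite{Sch} and \cite{BHB}, treats arbitrary equations whose rank is exponentially large in the degree. The methods of \cite{DRS}, \cite{EM} and \cite{EMS} allow large degree, but need a transitive group action. Borovoi and Rudnick \cite{BR} compared the two answers, and Wei and Xu \cite{WX} showed that on a symmetric space the Hardy--Littlewood product has to be twisted by the elements of the Brauer group and summed over them. Both methods break down as soon as one further equation is imposed on a matrix of determinant one. The group action is lost, and the determinant has degree $n$, only $n^2$ variables, and a singular locus of codimension four. For a general hypersurface in $SL_n$, the best result we know is the upper bound of Gorodnik and Nevo \cite{GN}, which saves an exponent of order $n^{-3}$ over the number of all points. In this paper we obtain an asymptotic formula, and show that the formula of \cite{WX} persists on these non-homogeneous varieties.

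Let $V$ be the space of all $n\times n$ matrices (the \emph{general case}) or of symmetric $n\times n$ matrices (the \emph{symmetric case}). Fix an integer $a\neq0$. Let $\X\subset V$ be the scheme over $\Z$ defined by $\det v=a$, let $X$ be its generic fiber, and put
$$\kappa=\dim V-n .$$
Let $G=SL_n\times SL_n$ in the general case, and let $G$ be the diagonal of this group in the symmetric case. Then $X$ is a homogeneous space under $(x,z)\cdot v=xvz^t$. The gauge form $dv/d\det$ defines a measure $\mu_p$ on $X(\Q_p)$ for every prime $p$, and a measure $\nu_c$ on the real hypersurface $\det v=c$ for every $c\in\R$. We fix open compact sets $\mathcal U_p\subset\X(\Z_p)$, equal to $\X(\Z_p)$ for almost all $p$, and write $\mathcal U=\prod_p\mathcal U_p$.

The group $Br(X)/Br(\Q)$ is trivial in the general case. In the symmetric case it has order two, and its generator evaluates to the Hasse--Witt symbol $h_p(v)=\prod_{i<j}(t_i,t_j)_p$, where $\diag(t_1,\dots,t_n)$ is a diagonalization of $v$ (see \cite[\S6]{WX}). Below, $\xi$ runs over this group, and $\xi_p$ denotes the function $1$ or $h_p$. On $\X(\Z_p)$ one has $h_p=1$ if $p\nmid 2a$. We extend $h_\infty$ to real matrices of rank $n-1$ by replacing the zero eigenvalue by one which gives the determinant the sign of $a$.

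Let $f=(f_1,\dots,f_R)$ be polynomials on $V$ with integer coefficients and degrees $1\le d_i\le d$. Let $F=(F_1,\dots,F_R)$ be their leading forms and $\Delta=d_1+\dots+d_R$. The \emph{rank} $\rk(f)$ is the least codimension in $V(\C)$ of a set
$$\Big\{v:\ \nabla\sum_{d_i=j}c_iF_i\,(v)=0\Big\},$$
where $1\le j\le d$ and the complex numbers $c_i$ are not all zero. The empty set has infinite codimension, so linear forms are only required to be independent. We write $\|\cdot\|$ for the operator norm of a matrix and $|\cdot|$ for the maximum norm of a vector.

\begin{definition}
For $b\in\Z^R$, $s\in\R^R$ and a function $w$ on $V(\R)$, set
$$N_p(b,\xi)=\lim_{k\to\infty}p^{kR}\int_{v\in\mathcal U_p,\ f(v)\equiv b\bmod p^k}\xi_p\,d\mu_p,$$
$$N_\infty(w,s,\xi)=\lim_{\tau\to0}\,(2\tau)^{-R}\int_{|F(v)-s|\le\tau}w\,\xi_\infty\,d\nu_0 .$$
\end{definition}

Our main result is the following.

\begin{thm}\label{main}
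Let $K=128(R+4)(80dR)^d$. Suppose that $\rk(f)\ge K$ and $n\ge32d^2K^2$. There are $\delta>0$ and $l\ge1$ such that, for every smooth $w$ supported in $\|v\|\le1$,
$$\sum_{\substack{v\in\X(\Z)\cap\,\mathcal U\\ f(v)=b}}w(v/T)=T^{\kappa-\Delta}\sum_{\xi\in Br(X)/Br(\Q)}N_\infty(w,b_T,\xi)\prod_pN_p(b,\xi)+O(\|w\|_{C^l}T^{\kappa-\Delta-\delta})$$
uniformly in $b\in\Z^R$ and $T\ge2$, where $b_T=(b_iT^{-d_i})_i$. The local densities exist, the products converge absolutely, and the sum over $\xi$ is $O(\|w\|_{C^l})$.
\end{thm}

\begin{cor}\label{sharp}
Under the same hypotheses, fix $b$ and a norm on $V(\R)$, and let $w_0$ be the characteristic function of its unit ball. The number of $v\in\X(\Z)\cap\mathcal U$ of norm at most $T$ with $f(v)=b$ is
$$cT^{\kappa-\Delta}+O(T^{\kappa-\Delta-\delta}),\qquad c=\sum_\xi N_\infty(w_0,0,\xi)\prod_pN_p(b,\xi),$$
for some $\delta>0$. One has $c>0$ if there are non-singular solutions $v_p\in\mathcal U_p$ of $\det v=a$, $f(v)=b$ for all $p$, and a non-singular real solution $v_\infty$ of $\det v=0$, $F(v)=0$, such that $\prod_{p\le\infty}\xi_p(v_p)=1$ for all $\xi$.
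\end{cor}

These results rest on a Weyl inequality. Write $e(t)=e^{2\pi it}$, and let $\langle t\rangle$ be the distance from $t$ to $\Z$. For $\alpha\in\R^R$ put
$$S(\alpha)=\sum_{v\in\X(\Z)\cap\,\mathcal U}w(v/T)\,e(\alpha\cdot f(v)),\qquad Q(\alpha)=\min_{q\ge1}\ \max\Big(q,\ \max_iT^{d_i}\langle q\alpha_i\rangle\Big).$$

\begin{thm}\label{weyl}
Let $A\ge1$ be an integer and $K=128A(80dR)^d$. Suppose that $\rk(f)\ge K$ and $n\ge32d^2K^2$. There is $l$ such that, for all $w$ as above, all $\alpha$ and all $\epsilon>0$,
$$S(\alpha)\ll_\epsilon\|w\|_{C^l}\,T^{\kappa+\epsilon}\,Q(\alpha)^{-A}.$$
\end{thm}

We have not optimized the constants. The proof uses that $X$ has small codimension in $V$, and it does not cover spaces such as $Sp_{2n}$.

The idea is to factor almost every integral point as $v=xyz^t$, where $x,z\in SL_n(\Z)$ are reduced bases of two lattices attached to $v$ and have size about $P$, a small power of $Q(\alpha)$. This turns $S(\alpha)$ into a bilinear sum, in the spirit of Vinogradov and of the orbital circle method of Bourgain and Kontorovich \cite{BK}. Dropping the condition $\det y=a$ costs a factor $P^{O(n)}$. We spread this cost over a moment of order $2n$, and recover it by showing that a sum of $2n$ translates of $f$ has rank about $2nK$. In Section \ref{sec.fact} we construct the factorization and bound the set where it fails. Section \ref{sec.rank} contains the estimate for the rank. Theorem \ref{weyl} is proved in Section \ref{sec.weyl}, and Theorem \ref{main} in Section \ref{sec.main}, where homogeneous dynamics supplies the major arcs. Section \ref{sec.appl} gives applications, one of which needs no hypothesis on the rank.

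Implied constants may depend on $n,a,f,A$ and $\mathcal U$, and $T$ is always large. We write $B\lesssim B'$ if $B\ll_\epsilon T^\epsilon B'$ for every $\epsilon>0$. For positive definite matrices, $\asymp$ refers to the associated quadratic forms.

\section{Factorization of integral points}\label{sec.fact}

In this section $n\ge10$. Write $v=k\diag(t_1,\dots,t_n)k'$ with $k,k'\in SO(n)$ and $|t_1|\ge\dots\ge|t_n|$, where $k'=k^t$ in the symmetric case. By the classical Jacobian formula, $\nu_c$ is a constant multiple of
\begin{equation}\label{jac}
\frac{\prod_{i<j}|t_i-t_j|}{|t_1\cdots t_{n-1}|}\,dt_1\cdots dt_{n-1}\,dk,\qquad t_n=\frac{c}{t_1\cdots t_{n-1}},
\end{equation}
in the symmetric case. In the general case the numerator is $\prod_{i<j}|t_i^2-t_j^2|$ and $dk$ becomes $dk\,dk'$. These densities are bounded on bounded sets. The map $v\mapsto v/T$ carries $\nu_a$ to $T^\kappa\nu_{a/T^n}$. We denote the singular values of $v/T$ by $\eta_1\ge\dots\ge\eta_n$.

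\begin{lem}\label{vol}
(1) For $0<\eta\le1$, the number of $v\in\X(\Z)$ with $\|v\|\le T$ and $\eta_1\cdots\eta_{n-1}\le\eta$ is $O(\eta^{1/2}T^\kappa)$.

(2) For $P>0$ and a positive diagonal matrix $D$, the number of $x\in SL_n(\Z)$ with $\|xD^{-1}\|\ll P$ is $O((P^n\det D)^{n-1})$.
\end{lem}

\begin{proof}
(1) By \cite{BH}, $\X(\Z)$ is a finite union of $G(\Z)$-orbits, and the stabilizers have finite covolume. Let $\Omega\subset X(\R)$ be defined by the two inequalities, and let $\mathcal O$ be a small compact neighborhood of $1$ in $G(\R)$. For an orbit $O$, the function $g\mapsto\sharp(g\cdot O\cap\mathcal O\cdot\Omega)$ on $G(\R)/G(\Z)$ is at least $\sharp(O\cap\Omega)$ on $\mathcal O$. By unfolding, its integral is $O(\nu_a(\mathcal O\cdot\Omega))$. Elements of $\mathcal O$ change singular values by bounded factors, so (\ref{jac}) gives the bound.

(2) The translates by these $x$ of a small neighborhood of $1$ are disjoint. They lie in a right translate of a ball of radius $O(P(\det D)^{1/n})$ in $SL_n(\R)$, and a ball of radius $r$ has volume $O(r^{n(n-1)})$.
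\end{proof}

A \emph{type} is a pair $D=\diag(\lambda_i)$, $D'=\diag(\lambda_i')$ whose entries are non-decreasing powers of $2$, with $D'=D$ in the symmetric case. Unless stated otherwise, we assume that
\begin{equation}\label{range}
1\le P,Y\le T^{1/20},\qquad Y^{-1}\ll\lambda_i,\lambda_i'\ll Y .
\end{equation}
Put $L=T/P^2$, $\Lambda=\det D$, $\Lambda'=\det D'$, and
$$\bar y=DyD'/L,\qquad\rho_i(D)=\prod_{j<i}\lambda_i/\lambda_j,\qquad\rho(D)=\prod_i\rho_i(D).$$
Let $M=P^{2\kappa}(\Lambda\Lambda')^{n-1}$ in the general case and $M=P^{2\kappa}\Lambda^{n-1}$ in the symmetric case. By Lemma \ref{vol} (2), there are $O(M)$ elements $(x,z)\in G(\Z)$ with $\|xD^{-1}\|,\|zD'^{-1}\|\ll P$.

Let $y^{(i)}$ be $y$ with the $i$-th row deleted, and in the symmetric case also the $i$-th column. Let $\theta_i$ be the product of the $n-1$ singular values of $\bar y^{(i)}$.

\begin{lem}\label{complete}
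If $y^{(i)}$ is prescribed and $\theta_i>0$, then the number of $y\in\X(\Z)$ with $\|\bar y\|\ll1$ is $\lesssim\theta_i^{-1}\prod_j\max(1,\lambda_j/\lambda_i)$. This holds for any $1\le L\le T$ and any ordering of the $\lambda_j$.
\end{lem}

\begin{proof}
Let $B=y^{(i)}$, and let $u$ be the $i$-th row of $y$, without its diagonal entry in the symmetric case. Then $B$ and $u$ determine $y$. We claim that $u$ lies in $\lesssim1$ classes modulo the row lattice $\Z^{n-1}B$.

In the general case, the index of the row lattice in the kernel of $u\mapsto\det y$ is the greatest common divisor of the maximal minors of $B$, and this divides $a$.

In the symmetric case put $J=\adj B$ and $\beta=\det B$, so that $uJu^t\equiv-a\bmod\beta$. The $2\times2$ minors of $J$ are divisible by $\beta$. Fix one solution $u$. For another solution $u'$, with $s=uJu'^t$, we obtain
$$s^2\equiv a^2,\qquad(uJu^t)\,u'J\equiv s\,uJ\pmod\beta .$$
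The first congruence leaves $\lesssim1$ values of $s$ modulo $\beta$. The second says that $au'+su\in\Z^{n-1}B$, which leaves at most $|a|^{n-1}$ classes of $u'$ for each $s$. The claim follows.

Two rows in the same class differ by $cB$ with $c\in\Z^{n-1}$, and the vector $\bar c=(c_j\lambda_i/\lambda_j)_{j\ne i}$ satisfies $|\bar c\,\bar y^{(i)}|\ll1$. This ellipsoid contains a ball of radius $\gg1$ and has volume $O(\theta_i^{-1})$, so it is covered by $O(\theta_i^{-1})$ unit cubes. Each cube contains $O(\prod_j\max(1,\lambda_j/\lambda_i))$ of the vectors $\bar c$.
\end{proof}

\begin{lem}\label{skew}
Let $Y^{-n}\le\eta\le1$ and $\mathcal Y=\{y\in\X(\Z):\|\bar y\|\ll1,\ \|\adj\bar y\|\gg\eta\}$. Every $y\in\mathcal Y$ has $\max_i\theta_i\gg\eta$, and
$$M\cdot\sharp\mathcal Y\lesssim\eta^{-1}T^\kappa\cdot\begin{cases}\min(\rho_n(D),\rho_n(D'))&\text{in the general case,}\\ \rho_{n-1}(D)&\text{in the symmetric case.}\end{cases}$$
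\end{lem}

\begin{proof}
The matrix $y^{(i)}$ lies in a box with $O(M^{-1}T^\kappa\Lambda^{-1}\lambda_i^n)$ integral points, and $\prod_j\max(1,\lambda_j/\lambda_i)=\rho_i(D)\Lambda\lambda_i^{-n}$. By Lemma \ref{complete}, the number of $y$ with $\theta_i\gg\theta$ is
\begin{equation}\label{onei}
\lesssim\theta^{-1}M^{-1}T^\kappa\rho_i(D).
\end{equation}
Note that $\rho_i(D)$ increases with $i$. In the general case $\max_i\theta_i\asymp\|\adj\bar y\|$, and the lemma follows by applying (\ref{onei}) to $y$ and to $y^t$.

In the symmetric case put $J=\adj\bar y$, so that $\theta_i=|J_{ii}|$. One has $|\det\bar y|\ll(Y^2/L)^n\le T^{-7}\eta^2$, and therefore
$$J_{ij}^2=J_{ii}J_{jj}+O(T^{-7}\eta^2).$$
Hence $\max_i\theta_i\gg\eta$. If the maximum is attained at some $i<n$, then (\ref{onei}) suffices.

Suppose that it is attained at $n$, and put $\tau=\max_{k<n}|\bar y_{kn}|$. If $\tau=0$, then $\det y^{(n)}$ divides $a$ and $\theta_n\ll(Y^2/L)^{n-1}$, which is impossible. So $\tau\gg(LY^2)^{-1}\ge T^{-2}$. The equations $(\bar yJ)_{kn}=0$ for $k<n$ give
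$$\tau^2\theta_n^2\ll\max_{i<n}J_{in}^2\ll\theta_n\max_{i<n}\theta_i+T^{-7}\eta^2 .$$
Thus $\theta_i\gg\tau^2\eta$ for some $i<n$. Restrict $\tau$ to a dyadic interval. Then $n-2$ entries of $y^{(i)}$ are confined to shorter intervals, which multiplies the number of choices for $y^{(i)}$ by $O((\tau+Y^2/L)^{n-2})=O(\tau^2)$. This cancels the factor $\tau^{-2}$ in (\ref{onei}).
\end{proof}

We now attach a quadratic form to $v\in V(\R)$:
$$\Sigma_P(v)=P^{-2}\sum_\sigma\sigma\,(T^{-2}vv^t+\sigma^2)^{-1},$$
where $\sigma$ runs over the powers of $2$ in $[P^{-2n},1]$. If $\|v\|\le T$, it is diagonal in an eigenbasis of $vv^t$, with eigenvalues $\asymp(P\beta_i)^{-2}$, where
$$\beta_i=\max(\eta_i^{1/2},P^{-n}).$$

\begin{definition}
An element $g=(x,z)\in G(\Z)$ is \emph{adapted to $v$}, with type $(D,D')$, if $x^t\Sigma_P(v)x\asymp D^2$ and $z^t\Sigma_P(v^t)z\asymp D'^2$.
\end{definition}

A Minkowski reduced form is comparable to its diagonal part, and its diagonal entries are comparable to the squares of its successive minima (see \cite[Chapter 12]{Ca}). So reduced bases of the two forms give an adapted element, whose type records the successive minima of $\Z^n$ up to bounded factors.

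\begin{lem}\label{factor}
Let $g$ be adapted to $v=g\cdot y$, where $\|v\|\le T$. The singular values of $xD^{-1}/P$ and of $zD'^{-1}/P$ are $\asymp\beta_i$, and those of $\bar y$ are $\asymp\eta_i/\beta_i^2\le1$. If $v\in\X(\Z)$, then $\beta_1\cdots\beta_{n-1}\asymp\Lambda^{-1}\asymp\Lambda'^{-1}$.
\end{lem}

\begin{proof}
The matrices $b=\Sigma_P(v)^{1/2}xD^{-1}$ and $b'=\Sigma_P(v^t)^{1/2}zD'^{-1}$ are bounded and have bounded inverses. Moreover
$$\bar y=L^{-1}b^{-1}\,\Sigma_P(v)^{1/2}\,v\,\Sigma_P(v^t)^{1/2}\,(b'^t)^{-1}.$$
This gives the singular values. In particular $\prod_i\beta_i\asymp P^{-n}\Lambda^{-1}\gg T^{-n/10}$. If $\det v=a$, then $\prod_i\eta_i^{1/2}\asymp T^{-n/2}$. So $\beta_n=P^{-n}$, and the last assertion follows.
\end{proof}

The next proposition says that few points lead far into the cusp. Symmetric matrices of fixed determinant in skew regions are also counted in \cite{SSS} and \cite{Ta}.

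\begin{prop}\label{cusp}
Let $1\le P,Y\le T^{1/20}$. The number of $v\in\X(\Z)$ with $\|v\|\le T$ for which $\Sigma_P(v)$ or $\Sigma_P(v^t)$ has a successive minimum outside $[Y^{-1},Y]$ is $\lesssim T^\kappa Y^{-n/8}$.
\end{prop}

\begin{proof}
By Lemma \ref{vol} (1) we may assume that $Y$ is large and that $\eta_1\cdots\eta_{n-1}\ge\eta:=Y^{-n/4}$. One has $\Sigma_1(v)\asymp I$ and $\Sigma_{2P}(v)\asymp\Sigma_P(v)$. Replace $P$ by the least of the numbers $2^{-k}P\ge1$ at which $v$ has the stated property. Then there is an adapted $g$ whose type satisfies (\ref{range}). After transposing if necessary, $\lambda_1\ll Y^{-1}$ or $\lambda_n\gg Y$. There are $\lesssim1$ choices for the new $P$ and the type, and we fix one.

By Lemma \ref{factor}, $1\ll\Lambda\ll Y^{n/8}$. Hence $\lambda_n/\lambda_1\gg Y^{7/8}$. The same lemma shows that $y=g^{-1}\cdot v$ lies in the set $\mathcal Y$ of Lemma \ref{skew}, and that $g$ lies in a set of $O(M)$ elements.

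Let $\gamma$ be an integral upper unitriangular matrix with $|\gamma_{ij}|\le\lambda_j/\lambda_i$. Then $D\gamma D^{-1}$ and its inverse are bounded, so $x$ may be replaced by $x\gamma$, and similarly for $z$. Thus each $v$ arises from at least $\rho(D)\rho(D')$ pairs $(g,y)$ in the general case, and at least $\rho(D)$ pairs in the symmetric case. In both cases Lemma \ref{skew} bounds the number of $v$ by
$$\lesssim\eta^{-1}T^\kappa\frac{\rho_{n-1}(D)}{\rho(D)}\le\eta^{-1}T^\kappa(\lambda_1/\lambda_n)^{n-2}\ll T^\kappa Y^{n/4-7(n-2)/8}\le T^\kappa Y^{-n/8}.\qedhere$$
\end{proof}

We need to choose the adapted element smoothly. For a positive definite $\Sigma$, put $\chi_D^0(\Sigma)=0$ unless $\Sigma$ is Minkowski reduced (with no sign conditions) and $\lambda_i^2\le\Sigma_{ii}<4\lambda_i^2$ for all $i$. In that case let $\chi_D^0(\Sigma)$ be the reciprocal of the number of $x\in SL_n(\Z)$ such that $x^t\Sigma x$ is reduced. Fix a smooth, compactly supported, right $O(n)$-invariant probability density $\psi$ on $GL_n(\R)$, and define
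$$\chi_D(c^tc)=\int_{GL_n(\R)}\chi_D^0(c^tk^tkc)\,\psi(k)\,dk\qquad(c\in GL_n(\R)).$$
Then $\chi_D(\Sigma)\ne0$ implies $\Sigma\asymp D^2$, and
\begin{equation}\label{unity}
\sum_D\sum_{x\in SL_n(\Z)}\chi_D(x^t\Sigma x)=1,
\end{equation}
where $D$ is not restricted by (\ref{range}). Since $\chi_D(c^t\Sigma c)=\int\chi_D^0(c^tk^tkc)\psi(k\Sigma^{-1/2})\,dk$, every derivative of $\Sigma\mapsto\chi_D(c^t\Sigma c)$ at $\Sigma=I$ is bounded independently of $c$ and $D$.

For $g\in G(\Z)$, $y\in V(\R)$ and $v=g\cdot y$, put
$$W_g(y)=w(v/T)\,\chi_D(x^t\Sigma_P(v)x)\,\chi_{D'}(z^t\Sigma_P(v^t)z),$$
omitting the last factor in the symmetric case.

\begin{lem}\label{smooth}
Suppose that $\|w\|_{C^l}\le1$ and $Y^2\log T\le P$. On the support of $W_g$ one has $\|x\|\|z\|\ll P^3$ and $\|y\|\ll LY^2$. The derivatives of $W_g$ of order $k\le l$ are $O((P^3/T)^k)$.
\end{lem}

\begin{proof}
The first assertions follow from Lemma \ref{factor}, and they give the required bound for the derivatives of $w(v/T)$. For the other factors, put
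$$\hat v=\frac1T\begin{pmatrix}0&v\\ v^t&0\end{pmatrix},\qquad\Theta(v)^2=P^2\begin{pmatrix}\Sigma_P(v)&0\\0&\Sigma_P(v^t)\end{pmatrix}=\sum_\sigma\im(\hat v-i\sigma)^{-1},$$
with $\Theta=\Theta(v)$ positive definite. Replace $y$ by $y+u$, and let $v'=g\cdot u$. Then
$$\Theta^{-1}\Theta(v+v')^2\Theta^{-1}=\sum_\sigma\im\big(\Theta(\hat v-i\sigma)\Theta+\Theta\hat v'\Theta\big)^{-1}.$$
The matrix $\Theta(\hat v-i\sigma)\Theta$ is normal. Its eigenvalues have modulus $\asymp|t-i\sigma|/\max(|t|,P^{-2n})\gg1$, where $t$ runs over the eigenvalues of $\hat v$. Since $g$ is adapted to $v$, one has $\|\Theta\hat v'\Theta\|\ll P^2Y^2\|u\|/T$. By the Neumann series, the derivatives of the right side of order $k\geq 1$ at $u=0$ are $O((P^2Y^2/T)^k\log T)$. Now use the chain rule and the bounds for $\chi_D$, with $c=\Sigma_P(v)^{1/2}x$, and likewise for $\chi_{D'}$.
\end{proof}

\section{The rank of a sum of translates}\label{sec.rank}

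All varieties in this section are complex. We use the following consequence of the affine dimension theorem: if $Z$ is defined by homogeneous equations and $E$ is a linear subspace, then $\codim Z\ge\codim_E(Z\cap E)$.

Let $F$ be a form of degree $j\ge1$ on $M_n$ such that $\{\nabla F=0\}$ has codimension at least $K$. Let $\tilde F$ be the associated symmetric multilinear form. Define the matrix $\Phi(A_1,\dots,A_{j-1})$ by
$$\tilde F(A_1,\dots,A_{j-1},A)=\tr(\Phi(A_1,\dots,A_{j-1})^tA).$$
Put $\mathcal R=M_{n\times K}\times M_K\times M_{n\times K}$ and $\varpi(x,U,z)=xUz^t$. The proof of the next lemma is a geometric version of the replacement argument for small-bias generators (compare \cite{Vi}).

\begin{lem}\label{block}
The subvariety $Z_0\subset\mathcal R^{j-1}\times M_{n\times K}^2$ defined by
$$x^t\,\Phi(\varpi(r_1),\dots,\varpi(r_{j-1}))\,z=0$$
has codimension at least $K$.
\end{lem}

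\begin{proof}
Let $E\subset M_n$ be a linear subspace of codimension $c$, and put $c'=\min(c,K)$. We claim that $\codim\varpi^{-1}(E)\ge c'$. Choose $c'$ elementary matrices $e_{i_k}e_{j_k}^t$ which are independent modulo $E$. Restrict to the linear subspace of $\mathcal R$ on which, for $k\le c'$, the $k$-th columns of $x$, $U$ and $z$ are $s_ke_{i_k}$, $s_k'e_k$ and $s_k''e_{j_k}$, and all other columns vanish. There the condition is $s_ks_k's_k''=0$ for all $k\le c'$. This proves the claim.

Restricting to the diagonal shows that $\{\Phi=0\}$ has codimension at least $K$ in $M_n^{j-1}$. We substitute $A_k=\varpi(r_k)$ for one $k$ at a time. Let $\mathcal B_c$ be the set of values of the other variables at which the linear map $A_k\mapsto\Phi$ has rank $c$. Before the substitution, the zero locus has codimension $\min_c(\codim\mathcal B_c+c)$. After it, by the claim, the codimension is at least $\min_c(\codim\mathcal B_c+\min(c,K))$. So it remains at least $K$.

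Finally, if $\Phi\ne0$, then the condition $x^t\Phi z=0$ has codimension at least $K$ in $(x,z)$. Indeed, $\Phi z=0$ has codimension at least $K$ in $z$, and otherwise one gets at least $K$ independent linear conditions on $x$.
\end{proof}

\begin{prop}\label{rank}
Let $t\le\lfloor m/(jK)\rfloor^2$ and fix $t$ signs. The variety $Z$ of those $(x_s,z_s)_{s\le t}\in(M_{n\times m}^2)^t$ and $U_1,\dots,U_{j-1}\in M_m$ for which the linear form
$$U\longmapsto\sum_{s\le t}\pm\tilde F(x_sU_1z_s^t,\dots,x_sU_{j-1}z_s^t,x_sUz_s^t)$$
vanishes on $M_m$ has codimension at least $tK$.
\end{prop}

\begin{proof}
Choose disjoint subsets $I_{b,k}\subset\{1,\dots,m\}$ of size $K$, for $b\le\lfloor m/(jK)\rfloor$ and $k\le j$. Assign distinct pairs $(b_s,b_s')$ to the indices $s$. Let $E$ be the linear subspace on which $x_s$ is supported on the columns $\bigcup_kI_{b_s,k}$, $z_s$ is supported on the columns $\bigcup_kI_{b_s',k}$, and $U_k$ is supported on $\bigcup_sI_{b_s,k}\times I_{b_s',k}$. Then $E$ is a product of $t$ copies of $\mathcal R^{j-1}\times M_{n\times K}^2$. If $U$ is supported on $I_{b_s,j}\times I_{b_s',j}$, only the $s$-th term of the sum survives, and it gives the equations of $Z_0$ in the $s$-th copy. Hence $Z\cap E\subset Z_0^t$, and Lemma \ref{block} applies.
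\end{proof}

\section{Weyl's inequality}\label{sec.weyl}

We use the following form of Weyl differencing combined with Davenport's shrinking lemma (see \cite[Lemmas 2.1--2.4]{Bi}). Let $\varphi$ be a real polynomial of degree at most $j\ge2$ in $N$ variables. Let $\Psi$ be its $j$-fold difference, which is a multilinear form, and let $E_1,\dots,E_N$ be the standard basis. For $1\le P\le H$,
\begin{equation}\label{birch}
\Big|H^{-N}\sum_{U\in\Z^N\cap[0,H]^N}e(\varphi(U))\Big|^{2^{j-1}}\ll_{j,N}(\log2H)^N\,\mathfrak p,
\end{equation}
where $\mathfrak p$ is the proportion of the integral $(U_1,\dots,U_{j-1})$ with $|U_i|\le P$ such that $\langle\Psi(U_1,\dots,U_{j-1},E_k)\rangle\le P^{j-1}H^{-j}$ for all $k$.

The rest of this section proves Theorem \ref{weyl}. We normalize $\|w\|_{C^l}\le1$, with $l$ large in terms of $n,d,R,A$. The characteristic function of $\mathcal U$ agrees on $\X(\Z)$ with a function $\phi:V(\Z)\to\{0,1\}$ of some fixed period $q_0$. Put $B=A(40dR)^d$, so that $K=2^{d+7}B$.

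\subsection*{Choice of a degree}
Let $Q=Q(\alpha)$. Define $Q_j$ in the same way, using only the $\alpha_i$ with $d_i=j$, and put $Q_j=1$ if there are none. Multiplying denominators shows that $Q\le\prod_jQ_j$. Taking $q=1$ shows that $Q_j\le T^d$. Choose $j$ so that $(40dR)^j\log Q_j$ is maximal, and define $P$ by
\begin{equation}\label{defP}
Q_j=P^{20dR}.
\end{equation}
Summing geometric series gives $\prod_{j'>j}Q_{j'}\le P$ and $Q^A\le P^B$. In particular there is $q_1\le P$ with
\begin{equation}\label{higher}
\langle q_1\alpha_i\rangle\le PT^{-d_i}\qquad\text{whenever }d_i>j .
\end{equation}
Also $P\le T^{1/20}$. It suffices to prove that $S(\alpha)\lesssim T^\kappa P^{-B}$. By Lemma \ref{vol} (1) we may assume that $P\ge(\log T)^2$. Put
$$Y=P^{8B/n}\le P^{1/4}.$$
Then Lemma \ref{smooth} applies.

\subsection*{The bilinear sum}
Insert (\ref{unity}) for $\Sigma_P(v)$ into $S(\alpha)$, and in the general case also for $\Sigma_P(v^t)$. By Proposition \ref{cusp}, applied with a constant multiple of $Y$, the types with an entry outside $[Y^{-1},Y]$ contribute $\lesssim T^\kappa Y^{-n/8}=T^\kappa P^{-B}$. There are $\lesssim1$ other types, and we fix one.

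Suppose that $W_g(y)\ne0$ and $y\in\X(\Z)$. By Lemma \ref{factor}, $\beta_1\cdots\beta_{n-1}\gg Y^{-n}\ge P^{-n/4}$. Hence $\beta_i^2=\eta_i$ for $i<n$, and $y$ belongs to the set $\mathcal Y$ of Lemma \ref{skew} with $\eta=1$. That lemma gives
\begin{equation}\label{total}
M\cdot\sharp\mathcal Y\lesssim T^\kappa Y^{2n}.
\end{equation}
Moreover $xD^{-1}/P$ is bounded, and some $n-1$ of its columns have an exterior product of norm $\gg Y^{-n}$. The same holds for $zD'^{-1}/P$. We split the set of $g$ which occur into at most $n^2$ parts according to the omitted columns. Fix one part $\mathcal G$, so that $\sharp\mathcal G\ll M$. It remains to bound $M\sum_{y\in\mathcal Y}|\Xi(y)|$, where
$$\Xi(y)=M^{-1}\sum_{g\in\mathcal G}\phi(g\cdot y)\,W_g(y)\,e(\alpha\cdot f(g\cdot y))\ll1 .$$
Note that $\Xi(y)$ is defined for all $y\in V(\Z)$.

Apply the general case of Lemma \ref{complete} to $x^t$, with $1,D^{-1},I,P$ in place of $a,D,D',L$. It shows that the $n-1$ retained columns determine $x$ up to $\lesssim Y^{3n}$ choices. These columns lie in a box with sides $\asymp P\lambda_k\ge P^{1/2}$, which contains $O((P^n\Lambda)^{n-1}Y^{2n})$ integral points. The same holds for $z$.

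Let $m=\lfloor n/2\rfloor-1$. Choose disjoint sets $I,I'$ of $m$ indices each, avoiding the omitted columns. Let $x^I$ and $z^{I'}$ be the corresponding $n\times m$ submatrices. We have shown:
\begin{equation}\label{free}
\parbox{0.85\textwidth}{the image of $M^{-1}\sum_{g\in\mathcal G}\delta_g$ under $g\mapsto(x^I,z^{I'})$ is $\lesssim Y^{10n}$ times the uniform probability measure on the integral points of a box whose sides are at least $P^{1/2}$.}
\end{equation}
In the symmetric case this uses that $I$ and $I'$ are disjoint.

\begin{lem}\label{moment}
One has $\sum_{y\in V(\Z)}|\Xi(y)|^{2n}\lesssim(LY^2)^{\dim V}P^{-87Bn}$.
\end{lem}

\begin{proof}
Define the surjection $\pi:M_n\to V$ by $\pi(C)=C$ in the general case and $\pi(C)=C+C^t$ in the symmetric case. For $U\in M_m$, let $\iota(U)$ be the image under $\pi$ of the matrix which has $U$ in the block $I\times I'$ and zeros elsewhere. Then
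$$g\cdot\iota(U)=\pi(x^IU(z^{I'})^t).$$
Let $H=T/P^5$, and fix a non-zero smooth $\omega\ge0$ supported in $(0,1)^{m^2}$. The function $\Xi$ is supported in $\|y\|\ll LY^2$, and $q_0q_1H\ll L$. By averaging over shifts, it is enough to prove that
\begin{equation}\label{local}
H^{-m^2}\sum_{U\in M_m(\Z)}\omega(U/H)\,|\Xi(y)|^{2n}\lesssim P^{-87Bn},\qquad y=y_0+q_0q_1\iota(U),
\end{equation}
uniformly in $y_0\in V(\Z)$.

For $d_i>j$, use (\ref{higher}) to write $\alpha_i=a_i/q_1+\alpha_i'$ with $|\alpha_i'|\le PT^{-d_i}$. The factors $\phi(g\cdot y)$ and $e(a_if_i(g\cdot y)/q_1)$ do not depend on $U$. By Lemma \ref{smooth}, the function $W_g(y)\prod_{d_i>j}e(\alpha_i'f_i(g\cdot y))$ has $k$-th derivatives $O((P^4/T)^k)$ in $y$, and hence $O(H^{-k})$ in $U$. Expanding the power, the left side of (\ref{local}) becomes $M^{-2n}\sum_{\mathbf g\in\mathcal G^{2n}}\mathcal S(\mathbf g)$, where
$$\mathcal S(\mathbf g)=H^{-m^2}\sum_U\Omega(U/H)\,e\Big(\sum_{s\le2n}\pm\sum_{d_i\le j}\alpha_if_i(g_s\cdot y)\Big).$$
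Here $\Omega$ depends on $\mathbf g$, is supported in $(0,1)^{m^2}$, and satisfies $\|\Omega\|_{C^l}\ll1$. The $j$-fold difference of the phase is $\sum_{d_i=j}\alpha_i\Psi_i$, where
$$\Psi_i(U_1,\dots,U_j)=(q_0q_1)^j\sum_{s\le2n}\pm\tilde F_i(g_s\cdot\iota(U_1),\dots,g_s\cdot\iota(U_j))$$
and $\tilde F_i$ is the $j$-fold difference of $F_i$.

For integral $U_1,\dots,U_{j-1}$ with entries at most $P$ in absolute value, consider the integral matrix $(\Psi_i(U_1,\dots,U_{j-1},E_k))_{i,k}$. Its entries are $O(P^{5j})$. Call the tuple \emph{singular} if the rows of this matrix are linearly dependent. A non-singular tuple cannot satisfy
$$\Big\langle\sum_{d_i=j}\alpha_i\Psi_i(U_1,\dots,U_{j-1},E_k)\Big\rangle\le P^jH^{-j}=P^{6j}T^{-j}\qquad\text{for all }k.$$
Indeed, Cramer's rule applied to a non-zero maximal minor would give $1\le q\ll P^{5jR}$ with $\langle q\alpha_i\rangle\ll P^{6jR}T^{-j}$ for all $i$ with $d_i=j$. This contradicts (\ref{defP}).

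Let $\mathfrak p(\mathbf g)$ be the proportion of singular tuples. We claim that
\begin{equation}\label{single}
\mathcal S(\mathbf g)\lesssim\mathfrak p(\mathbf g)^{2^{1-j}}+P^{-87Bn}.
\end{equation}
For $j\ge2$, expand $\Omega$ in an absolutely convergent Fourier series and apply (\ref{birch}). The additional linear phases do not affect the $j$-fold difference. For $j=1$ there is only the empty tuple. If it is singular, (\ref{single}) is trivial. If not, some coefficient of the linear phase is at distance more than $P/H$ from $\Z$, and Poisson summation gives (\ref{single}).

Every non-trivial complex combination of the forms $F_i\circ\pi$ of degree $j$ satisfies the hypothesis of Section \ref{sec.rank}. Since $n\ge32d^2K^2$, one has $2n\le\lfloor m/(jK)\rfloor^2$. Apply Proposition \ref{rank} with $t=2n$, and let the combination vary in a projective space of dimension less than $R$. It follows that the singular tuples, together with the $(x_s^I,z_s^{I'})_s$, lie in a fixed variety of codimension at least $2nK-R$.

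A fixed variety of codimension $c$ contains a proportion $O(N^{-c})$ of the integral points of any box with sides at least $N$. By (\ref{free}),
$$M^{-2n}\sum_{\mathbf g}\mathfrak p(\mathbf g)\lesssim Y^{20n^2}P^{-(2nK-R)/2}=P^{160Bn-Kn+R/2}\le P^{-2^{d-1}\cdot87Bn}.$$
Now (\ref{local}) follows from (\ref{single}) and H\"older's inequality.
\end{proof}

\subsection*{Return to the determinant equation}
Let $\mathcal E=\{y\in\mathcal Y:|\Xi(y)|>2P^{-17B}\}$. By (\ref{total}), the other points of $\mathcal Y$ contribute $\lesssim T^\kappa Y^{2n}P^{-17B}=T^\kappa P^{-B}$. So it remains to show that $M\cdot\sharp\mathcal E\lesssim T^\kappa P^{-B}$.

Choose $q\le Q$ with $\alpha_i=a_i/q+\alpha_i'$ and $|\alpha_i'|\le QT^{-d_i}$ for all $i$. Each term of $\Xi$ is the product of a function of period $q_0q$ and a function whose gradient is $O(QP^3/T)$. Put $H'=TP^{-20B}$. If $u\in V(\Z)$ has entries at most $H'$ in absolute value, then
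$$|\Xi(y+q_0qu)-\Xi(y)|\ll Q^2P^3H'/T\le P^{3-18B}.$$
Hence $|\Xi(y+q_0qu)|>P^{-17B}$ for $y\in\mathcal E$.

By Lemma \ref{skew}, each $y\in\mathcal E$ has an index $i$ with $\theta_i\gg1$. Let $u$ be supported on the $i$-th row, or on the $i$-th row and column in the symmetric case. There are at least $H'^n$ such $u$, also when $H'<1$. The point $y+q_0qu$ and the index $i$ determine $y^{(i)}$. By Lemma \ref{complete}, each point therefore arises from $\lesssim Y^{2n}$ pairs $(y,u)$. By Lemma \ref{moment},
$$H'^n\cdot\sharp\mathcal E\lesssim Y^{2n}\,\sharp\{y\in V(\Z):|\Xi(y)|>P^{-17B}\}\lesssim Y^{2n}(LY^2)^{\dim V}P^{-53Bn}.$$
Finally $M\le P^{2\kappa}Y^{2n(n-1)}$ and $P^{2\kappa}L^{\dim V}\le T^{\kappa+n}$. Thus
$$M\cdot\sharp\mathcal E\lesssim T^\kappa Y^{4n^2}P^{-33Bn}=T^\kappa P^{-Bn},$$
and Theorem \ref{weyl} is proved.

\section{Counting the integral points via the circle method}\label{sec.main}

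Let $\Gamma_q$ be the principal congruence subgroup of $G(\Z)$ of level $q$. Write $\mu=\prod_p\mu_p$ and $\xi_{\rm fin}=\prod_p\xi_p$, with products over the finite primes. One has $\mu_p(\X(\Z_p))=1+O(p^{-2})$. We need two known results.

The first is effective equidistribution. Let $v_0\in\X(\Z)$ have stabilizer $G_0$. There are $c,k,\delta_0>0$ such that, for all $q$, all $g\in G(\R)$ and all $\varphi\in C_c^\infty(G(\R)/\Gamma_q)$,
\begin{equation}\label{equi}
\int_{G_0(\R)/G_0(\R)\cap\Gamma_q}\varphi(gg_0)\,dg_0=\int_{G(\R)/\Gamma_q}\varphi+O(q^c\|\varphi\|_{C^k}\|g\cdot v_0\|^{-\delta_0}),
\end{equation}
where both integrals are taken with respect to probability measures. In the symmetric case this is \cite[Proposition 2.3]{BG}. In the general case we only need it when $\varphi$ is a product of functions on the two factors. The left side is then a matrix coefficient of $SL_n(\R)$ at $(g\cdot v_0)v_0^{-1}$, and (\ref{equi}) is the uniform decay of matrix coefficients for $n\ge3$ (see \cite{Oh}).

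The second is the mass formula of \cite[\S4 and \S6]{BR}, in the form given in \cite[\S4 and \S6]{WX}. The weight of the orbit $\Gamma_q\cdot v_0$ is the quotient of the volumes of $G_0(\R)/G_0(\R)\cap\Gamma_q$ and $G(\R)/\Gamma_q$, for Haar measures matching $\nu_a$. Fix a connected component of $X(\R)$ and a residue class $\mathcal C\subset\prod_p\X(\Z_p)$ modulo $q$. Then the total weight of the $\Gamma_q$-orbits which lie in both is
\begin{equation}\label{mass}
\sum_\xi\xi_\infty\int_{\mathcal C}\xi_{\rm fin}\,d\mu ,
\end{equation}
where $\xi_\infty$ is evaluated on that component.

\begin{lem}\label{cong}
There are $c,\delta_1>0$ such that, for every function $\phi$ of period $q$ with $|\phi|\le1$ and every smooth $w$ supported in $\|v\|\le1$,
$$T^{-\kappa}\sum_{v\in\X(\Z)}\phi(v)w(v/T)=\sum_\xi\int w\,\xi_\infty\,d\nu_0\int_{\prod_p\X(\Z_p)}\phi\,\xi_{\rm fin}\,d\mu+O(q^c\|w\|_{C^1}T^{-\delta_1}).$$
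\end{lem}

\begin{proof}
We follow the unfolding argument of \cite{DRS} and \cite{BG}. The set $\X(\Z)$ is the union of $O(q^{\dim G})$ orbits $\gamma\Gamma_q\cdot v_0$, where $\gamma\in G(\Z)$ and $v_0$ lies in a fixed finite set. The sum of $w(v/T)$ over such an orbit is the value at $\gamma$ of the function
$$g\mapsto\sum_{v\in\Gamma_q\cdot v_0}w(g\cdot v/T)$$
on $G(\R)/\Gamma_q$. Average this function against a bump function of width $\tau$ at $\gamma$, taken to be a product in the general case. By Lemma \ref{vol} (1), this changes the value by $O(\tau\|w\|_{C^1}T^\kappa)$. Now unfold and apply (\ref{equi}), with $\delta_0<1$. The result is the weight of the orbit times $\int_{G(\R)\cdot v_0}w(v/T)\,d\nu_a$, with an error $O((q/\tau)^{O(1)}\|w\|_\infty T^{\kappa-\delta_0})$. Take $\tau$ to be a small negative power of $T$, and sum over the orbits using (\ref{mass}). This proves the lemma with $\nu_{a/T^n}$ in place of $\nu_0$.

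We compare these two measures in the coordinates (\ref{jac}). The region $|t_{n-1}|\le T^{-1/2}$ has measure $O(T^{-1/2})$ for both. Outside it, $|t_n|\ll T^{-2}$, the two integrands differ by $O(\|w\|_{C^1}/T)$, and the values of $\xi_\infty$ agree by definition.
\end{proof}

Assume now the hypotheses of Theorem \ref{main}, so that Theorem \ref{weyl} holds with $A=R+4$. For $r\in(\Q/\Z)^R$ of order $q$ and $\beta\in\R^R$, put
$$S_\xi(r)=\int_{\mathcal U}e(r\cdot f)\,\xi_{\rm fin}\,d\mu,\qquad I_\xi(\beta)=\int e(\beta\cdot F)\,w\,\xi_\infty\,d\nu_0 .$$
For $\alpha=r+(\beta_iT^{-d_i})_i$, Lemma \ref{cong} gives
\begin{equation}\label{major}
T^{-\kappa}S(\alpha)=\sum_\xi S_\xi(r)I_\xi(\beta)+O(q^c(1+|\beta|)\|w\|_{C^1}T^{-\delta_1}).
\end{equation}
Here we take $\delta_1\le1$, so that the error also absorbs the lower terms of $f$.

\begin{lem}\label{decay}
For each $\xi$, one has $S_\xi(r)\ll q^{-R-3}$ and $I_\xi(\beta)\ll\|w\|_{C^l}(1+|\beta|)^{-R-3}$.
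\end{lem}

\begin{proof}
Put $Q=q\max(1,|\beta|)$, and let $T$ be a sufficiently large fixed power of $2Q$. Any denominator $q'\le Q$ with $\langle q'\alpha_i\rangle\le QT^{-d_i}$ for all $i$ is then a multiple of $q$, so that $Q(\alpha)=Q$. Comparing (\ref{major}) with Theorem \ref{weyl} gives
$$\sum_\xi S_\xi(r)I_\xi(\beta)\ll\|w\|_{C^l}Q^{-R-3}$$
for every choice of $w$ and $\mathcal U$. In the general case, it remains to take $\beta=0$ or $r=0$.

In the symmetric case, take $\beta=0$ and a fixed $w\ge0$ concentrated near a matrix of rank $n-1$ at which $h_\infty=\pm1$. This bounds $S_1(r)\pm S_h(r)$. Next take $r=0$ and a fixed non-empty $\mathcal U$ on which $h_{\rm fin}=\pm1$. This bounds $I_1(\beta)\pm I_h(\beta)$. Both signs of $h_\infty$ occur, because changing two positive eigenvalues into negative ones changes $h_\infty$. Both signs of $h_{\rm fin}$ occur by Hilbert reciprocity, applied to the matrices $\diag(\pm a,\pm1,\dots,\pm1)$ in $\X(\Z)$.
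\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sum to be evaluated is $\int_{(\R/\Z)^R}S(\alpha)e(-\alpha\cdot b)\,d\alpha$. Let $\delta>0$ be small. The major arcs are the sets of $\alpha=r+(\beta_iT^{-d_i})_i$ with $q,|\beta|\le T^\delta$. They are disjoint, and outside them $Q(\alpha)>T^\delta$. The set where $Q(\alpha)\le Q$ has measure $O(Q^{R+1}T^{-\Delta})$. By Theorem \ref{weyl} and a dyadic decomposition, the minor arcs contribute $O(\|w\|_{C^l}T^{\kappa-\Delta-\delta})$.

On the major arcs we use (\ref{major}), and then complete the sum over $r$ and the integral over $\beta$ by Lemma \ref{decay}. If $\delta$ is small enough, we obtain, with the same error,
$$T^{\kappa-\Delta}\sum_\xi\Big(\sum_rS_\xi(r)e(-r\cdot b)\Big)\int_{\R^R}I_\xi(\beta)e(-\beta\cdot b_T)\,d\beta .$$
By Fourier inversion, the integral is the value at $b_T$ of the continuous density of $F_*(w\xi_\infty\nu_0)$. So it equals $N_\infty(w,b_T,\xi)$. By Lemma \ref{decay}, this density and its gradient are $O(\|w\|_{C^l})$.

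The absolutely convergent sum over $r$ is the product of the corresponding sums over $r\in(\Q_p/\Z_p)^R$. Each local sum converges absolutely, as one sees by choosing the other sets $\mathcal U_{p'}$ non-empty and with $\xi_{p'}$ constant on them. Its partial sum over $p^kr=0$ is the expression defining $N_p(b,\xi)$. Hence
\begin{equation}\label{series}
\prod_pN_p(b,\xi)=\sum_rS_\xi(r)e(-r\cdot b).
\end{equation}
The product converges absolutely, and it is bounded uniformly in $b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
After rescaling, we may assume that the ball of radius $2$ for the given norm lies in $\|v\|\le1$. Let $N_\infty^\pm(w)$ and $N_p^\pm$ be the parts of $N_\infty(w,0,1)$ and $N_p(b,1)$ which come from the sets where the Hasse--Witt symbol is $\pm1$. In the general case only the sign $+$ occurs.

The functionals $N_\infty^\pm$ are positive, and homogeneous of degree $\kappa-\Delta>0$ under dilation. So they are measures which give mass $O(\tau)$ to the shell between the radii $1-\tau$ and $1+\tau$. Choose smooth $w_-\le w_0\le w_+$ which differ only in this shell and satisfy $\|w_\pm\|_{C^l}\ll\tau^{-l}$. It follows that $N_\infty(w_0,0,\xi)$ exists. Apply Theorem \ref{main} to $w_\pm$, note that $b_T=O(1/T)$, and take $\tau$ to be a small negative power of $T$. This gives the asymptotic formula.

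Summing over $\xi$ shows that $c$ is $\sharp(Br(X)/Br(\Q))$ times the sum of the non-negative products $N_\infty^{\epsilon_\infty}(w_0)\prod_pN_p^{\epsilon_p}$, taken over the choices of signs with $\prod_{p\le\infty}\epsilon_p=1$. Consider the signs given by the points $v_p$ and $v_\infty$. Each factor is positive by the implicit function theorem, and the product converges absolutely. Hence $c>0$.
\end{proof}

\section{Applications and examples}\label{sec.appl}

In this section $\mathcal U=\prod_p\X(\Z_p)$. Nevo and Sarnak \cite{NS} showed that polynomials take almost prime values on $SL_n(\Z)$, and obtained prime values for the matrix entries themselves. For all systems of large rank we get the full Bateman--Horn asymptotic.

\begin{cor}\label{primes}
Under the hypotheses of Theorem \ref{main},
\begin{multline*}
\lim_{T\to\infty}T^{-\kappa}\sum_{\substack{v\in\X(\Z)\\ f_1(v),\dots,f_R(v)\ \mathrm{prime}}}w(v/T)\prod_i\log f_i(v)\\
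=\sum_\xi\int_{F_1,\dots,F_R>0}w\,\xi_\infty\,d\nu_0\ \prod_p\Big(1-\frac1p\Big)^{-R}\int_{v\in\X(\Z_p),\ p\nmid f_1\cdots f_R(v)}\xi_p\,d\mu_p .
\end{multline*}
\end{cor}

\begin{proof}
Sum Theorem \ref{main} over the vectors $b$ of primes $b_i\ll T^{d_i}$, with weight $\prod_i\log b_i$. The total weight is $O(T^\Delta)$, so the error is negligible. Insert (\ref{series}), and apply the prime number theorem for arithmetic progressions to each term. This is justified by absolute convergence. For each $\xi$, the limit is $\int_{s_i>0}N_\infty(w,s,\xi)\,ds$ times the product over $p$ of the mean values of $N_p(b,\xi)$ over $b\in(\Z_p^\times)^R$. Since $N_\infty$ and $N_p$ are the densities of the image measures under $F$ and $f$, this is the stated expression.
\end{proof}

The next result needs no hypothesis on the rank. For bounded degree and large $n$, it replaces the saving in \cite{GN} by the best possible one. Linear subspaces in general position show that it is sharp, by Corollary \ref{sharp}.

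\begin{cor}\label{sub}
There is $n_0(d,R)$ with the following property. Let $n\ge n_0(d,R)$, and let $W\subset V$ be a subvariety of codimension $c$ defined over $\Q$ by $R$ equations of degree at most $d$. Then
$$\sharp\{v\in\X(\Z)\cap W:\ \|v\|\le T\}\ll T^{\kappa-c}.$$
\end{cor}

\begin{proof}
We use Schmidt's regularization \cite{Sch}. Start with the homogeneous components of positive degree of the equations. Suppose that the current system has $s$ forms and rank less than $128(s+4)(80ds)^d$. By \cite[Corollary 2.3]{LZ}, some non-trivial rational combination of its forms of one degree is a sum of $O_{d,s}(1)$ products of rational forms of lower degree. For degree one this means that the combination is zero. Replace one form occurring in the combination by the factors of these products.

At each step the numbers of forms of degrees $d,d-1,\dots,1$ decrease lexicographically, and the new total is bounded in terms of $d$ and $s$. So the process ends with a system $f$ of $s=O_{d,R}(1)$ forms, which we scale to have integer coefficients. Theorem \ref{main} applies to $f$ once $n\ge n_0(d,R)$.

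The equations of $W$ are polynomials in $f$. Hence $W=f^{-1}(W')$, where $W'\subset\mathbb A^s$ is the closure of $f(W)$. Non-empty fibers of $f$ have codimension at most $s$, so $W'$ has codimension at least $c$. Thus $W'$ has $O(T^{\Delta-c})$ integral points $b$ with $b_i\ll T^{d_i}$. By Theorem \ref{main}, each of them has $O(T^{\kappa-\Delta})$ preimages of norm at most $T$ in $\X(\Z)$.
\end{proof}

Matrices with a given characteristic polynomial form a homogeneous space when the polynomial is irreducible. They are counted in \cite{EMS} and \cite{WX}, and uniform upper bounds are given in \cite{HOS} and \cite{BGS}. If only the determinant and a few other coefficients are prescribed, the variety is no longer an orbit under conjugation.

\begin{exa}
Let $R\ge1$, and let $n$ be sufficiently large in terms of $R$. Fix integers $a\ne0$ and $c_1,\dots,c_R$, and a norm on $M_n(\R)$. The number of $v\in M_n(\Z)$ of norm at most $T$ with
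$$\det v=a,\qquad\det(\lambda I-v)=\lambda^n+c_1\lambda^{n-1}+\dots+c_R\lambda^{n-R}+\cdots$$
is $cT^{n^2-n-R(R+1)/2}(1+O(T^{-\delta}))$, where $\delta>0$ and $c>0$ is the product of the local densities. In particular, the number of elements of $SL_n(\Z)$ of norm at most $T$ with any given trace is asymptotic to a positive multiple of $T^{n^2-n-1}$.
\end{exa}

\begin{proof}
By Newton's identities, the conditions prescribe the values of $f_i=\tr(v^i)$ for $i\le R$. The gradient of $f_i$ vanishes only at nilpotent matrices, which have codimension $n$. So $\rk(f)\ge n$, and Corollary \ref{sharp} applies. The map from a matrix to its characteristic polynomial is a submersion at every companion matrix. The companion matrix of $\lambda^n+c_1\lambda^{n-1}+\dots+c_R\lambda^{n-R}+(-1)^na$ therefore gives a non-singular solution over every $\Z_p$. The companion matrix of $\lambda^n$ gives a non-singular real solution of $\det v=0$, $F(v)=0$. Hence $c>0$.
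\end{proof}

\end{document}
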